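# A simply connected surface of general type with $p_g=0$ and $K^2=5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simply connected complex surface with ample canonical class, $p_g=0$ and $K^2=5$. It is infinitesimally rigid. We obtain it by smoothing, over the Witt vectors, a folded Hirzebruch surface that exists only in characteristic 3. Topological simple connectivity is deduced from a 3-adic estimate for formal functions along the diagonal.

## 1. Introduction

A simply connected minimal surface of general type with $p_g=0$ has $1\le K^2\le 8$, and it is a basic problem to decide which values occur. The known values are $K^2=1$ (Barlow [Ba]), $K^2=2$ (Lee–Park [LP]) and $K^2=3,4$ (Park–Park–Shin [PPS]). Szabó [Sz] recently found further examples with $K^2=4$. Lee–Nakayama [LN] treated $K^2\le4$ in positive characteristic.

The Lee–Park method stops at $K^2=4$ for a structural reason. At $K^2=5$ the expected number of moduli, $10-2K^2$, is zero, and every degeneration with Wahl singularities has a nonzero obstruction space. Reyes and Urzúa [RU] obtained symplectic examples with $K^2=5$ by rational blowdown, but left open whether they are complex.

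**Theorem.** *There is a smooth complex projective surface $S$ with $K_S$ ample and*
$$\pi_1(S)=1,\qquad p_g(S)=0,\qquad K_S^2=5.$$
*Moreover $H^i(S,T_S)=0$ for all $i$.*

By the theorems of Freedman and Friedman–Qin, $S$ is homeomorphic but not diffeomorphic to $\mathbb{CP}^2\#4\overline{\mathbb{CP}}{}^2$. By Aubin–Yau it has an Einstein metric of negative scalar curvature. Being rigid, $S$ is defined over a number field, and its reductions give algebraically simply connected examples in almost all characteristics. I know of no earlier simply connected rigid surface of general type (compare [BC]). The cases $K^2=6,7,8$ are not settled here.

**Method.** Over the Witt vectors the expected dimension is one rather than zero. We build a degenerate surface with a single obstruction equation, in which both the prime 3 and the smoothing parameter occur linearly. Its lift to characteristic zero is therefore a smoothing (§§2–4).

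Such a degeneration does not by itself control wild covers. Nor would trivial étale fundamental group suffice [HW]. One estimate (§5) resolves both difficulties: it shows that $\pi_1(S)$ is finite and that all covers are tame. The tame covers are then computed directly (§6).

Mixed characteristic degenerations were used by Mumford [Mu] and Rana–Tevelev–Urzúa [RTU]. Soukhanov [So] proposed smoothing self-glued rational surfaces. Our description of log structures follows Friedman, Kawamata–Namikawa and Gross–Siebert. The finiteness argument applies the method of Napier–Ramachandran [NR] to the diagonal. Reading ramification from radii of convergence is an idea from Dwork's theory of $p$-adic differential equations.

**Results used.**

* **(A)** [KK, FK] Let $X$ be proper, integral and log smooth over a log point, with log tangent sheaf $T$. Its log smooth liftings are étale locally unique. Across a square-zero extension they are obstructed in $H^2(T)$ and form a torsor under $H^1(T)$. The lifting functor has a hull with at most $h^2(T)$ relations. The proofs are étale local and apply unchanged to tame Deligne–Mumford stacks.
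* **(B)** [Il, §§6–7] On a log regular scheme, a finite étale cover of the locus of trivial log structure that is tame in codimension one extends to a Kummer étale cover. Kummer étale covers are invariant under log blow-ups.
* **(C)** [Ep] Let $O\subset O'$ be discrete valuation rings. Suppose the residue field of $O$ is algebraically closed and that of $O'$ is finitely generated over it. After a finite extension of $O$ and normalization, all ramification indices are one.
* **(D)** (The $L^2$ method; see [NR, §§1–2].) Let $Y$ be a complex projective manifold with $K_Y$ ample, and let $y\in Y$. For $\kappa\gg0$, on any covering space of $Y$, holomorphic sections of $K^\kappa$ take arbitrary values on any finite subset of the fibre over $y$.

Throughout, $p=3$, $k=\overline{\mathbb F}_3$ and $W=W(k)$.

## 2. A folded surface in characteristic 3

Fix $m\in k$ with $m^2+2m-1=0$. Since $m\notin\mathbb F_3$, the seven points
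$$0,\ \infty,\ 1,\ -1,\ m,\ -m,\ 2m-1$$
of $\mathbb P^1$ are distinct.

Let $z:Z\to\mathbb P^1$ be the first Hirzebruch surface, with negative section $E$ and fibre class $f$. Then $Z\setminus E$ is the total space of $\mathcal O(1)$. By partial fractions, write
$$\frac{(z^2-m^2)(z-2m+1)}{z^2-1}$$
as a difference of two rational sections of $\mathcal O(1)$ with one pole each, at $-1$ and at $1$ respectively. Their graphs $Q,R\in|E+2f|$ meet $E$ over $-1$ and $1$, and meet each other over $m,-m,2m-1$. Let $F_1,F_2$ be the fibres over $0,\infty$.

The divisor $D=E+Q+R+F_1+F_2$ has simple normal crossings and 11 nodes. The class $K_Z+D=E+3f$ is ample, and
$$(K_Z+D)^2=5,\qquad c_2(\Omega_Z(\log D))=4-(10-11)=5.\tag{1}$$

Each component $C$ of $D$ has an involution $\iota_C$ permuting its nodes. On $F_i$ we use a coordinate $w$ in which the nodes are $1,-1,\infty$.

| $C$ | $\iota_C$ | fixed nodes | exchanged nodes |
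|---|---|---|---|
| $Q$ | $m^2/z$ | $m,\ -m$ | $0\leftrightarrow\infty$, $\ -1\leftrightarrow 2m-1$ |
| $R$ | $m+2m^2/(z-m)$ | $1,\ 2m-1$ | $\infty\leftrightarrow m$, $\ 0\leftrightarrow -m$ |
| $E$ | $z/(z-1)$ | $0,\ -1$ | $1\leftrightarrow\infty$ |
| $F_1$ | $-w$ | on $Q$ | on $R$ and $E$ |
| $F_2$ | $-w$ | on $E$ | on $Q$ and $R$ |

The only fixed points that are not nodes are the points $P_i\in F_i$ where $w=0$.

**Lemma 1.**

(a) *If the seven points and $\iota_Q,\iota_R,\iota_E$ lift compatibly to an Artin local ring $A$ with residue field $k$, then $3=0$ in $A$.*

(b) *Consider triples $(\varphi_E,\varphi_Q,\varphi_R)$ of quadratic differentials on $\mathbb P^1$ with sum zero, where $\varphi_C$ has at most simple poles, lying at the nodes of $C$, and $\iota_C^*\varphi_C=-\varphi_C$. These triples form a line, and $\varphi_E\ne0$ for a nonzero triple.*

*Proof.* Normalize the lifted points as $0,\infty,1,a,b_1,b_2,b_3$. If $\iota_Q$ lifts, then $b_2=-b_1$ and $ab_3=b_1^2$. If $\iota_R$ also lifts, then $b_3=2b_1-1$ and $2b_1^2=(1-b_1)^2$. Hence
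$$b_1^2+2b_1-1=0,\qquad a=-1.\tag{2}$$
If $\iota_E$ lifts, then $a=2$. This proves (a).

The quadratic in (2) is separable. So no nonzero first-order deformation of the seven points preserves both $\iota_Q$ and $\iota_R$. Thus the 4-dimensional tangent space of $M_{0,7}$ injects into the sum of the anti-invariant parts of $H^1(C,T_C(-\text{nodes}))$ for $C=Q,R$. Each part has dimension $3-1=2$, so the map is bijective.

Dually, every quadratic differential with at most simple poles at the seven points is uniquely of the form $\varphi_Q+\varphi_R$. The admissible $\varphi_E$ form a line, which gives (b). ∎

Start at a fixed node, pass to the other component through it, apply the involution of that component, and continue. The 11 nodes fall into four chains $C_0,\dots,C_r$, with each node labelled by its $z$-coordinate:
$$\begin{aligned}
&1:\quad F_1\overset{0}{\frown}Q\overset{\infty}{\frown}F_2\overset{\infty}{\frown}R\overset{m}{\frown}Q,
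&&2:\quad Q\overset{-m}{\frown}R\overset{0}{\frown}F_1\overset{0}{\frown}E,\\
&3:\quad E\overset{-1}{\frown}Q\overset{2m-1}{\frown}R,
&&4:\quad R\overset{1}{\frown}E\overset{\infty}{\frown}F_2 .
\end{aligned}$$

Let $B$ be the seminormal curve obtained from $\bigsqcup C/\iota_C$ by identifying the images of the nodes of chain $j$ to a point $o_j$. Let $X$ be the pushout of $Z\leftarrow D\to B$. Since $\chi(\mathcal O_B)=5-11=\chi(\mathcal O_D)$, we have
$$\chi(\mathcal O_X)=1.\tag{3}$$
The surface $X$ has pinch points at the images of $P_1,P_2$. It has normal crossings away from these and the $o_j$.

## 3. A log smooth model

### 3.1 Four polygons

In the $(a,b)$-plane with affine lattice $(\frac12+\mathbb Z)\times\mathbb Z$, let $\Pi_j$ be the convex hull of the points below and their mirror images under $a\mapsto-a$. Label the edges counterclockwise, from the bottom edge to the top edge, by chain $j$. Mirror images of edges receive the same labels.

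Let $e_i$ be the primitive direction of edge $i$, and let $a_i$ be its first coordinate. Consecutive directions form a lattice basis. Define $d_i$ by $e_{i-1}+d_ie_i+e_{i+1}=0$.

| $j$ | right-hand vertices | labels $C_i$ | $a_i$ | $d_i$ |
|---|---|---|---|---|
| 1 | $(\frac12,0),(\frac32,1),(\frac32,2),(\frac12,3)$ | $F_1,Q,F_2,R,Q$ | $1,1,0,-1,-1$ | $-2,-1,-2,-1,-2$ |
| 2 | $(\frac12,0),(\frac32,1),(\frac32,2)$ | $Q,R,F_1,E$ | $1,1,0,-1$ | $-2,-1,-1,0$ |
| 3 | $(\frac32,0),(\frac12,1)$ | $E,Q,R$ | $1,-1,-1$ | $2,0,-2$ |
| 4 | $(\frac12,0),(\frac12,3)$ | $R,E,F_2$ | $1,0,-1$ | $0,0,0$ |

Every edge labelled $C$ has the same lattice length $\ell_C$. Here $\ell_E=3$, and $\ell_C=1$ otherwise.

Each node on $C$ determines an edge labelled $C$. Middle edges arise from two nodes and end edges from one. Let $M_{jC}$ be the sum of the corresponding $a_i$ over the nodes on $C$ in chain $j$. With columns $F_1,F_2,Q,R,E$,
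$$M=\begin{pmatrix}1&0&1&-2&0\\0&0&1&2&-1\\0&0&-2&-1&1\\0&-1&0&1&0\end{pmatrix}.\tag{4}$$
Deleting column $R$ leaves a matrix of determinant $\pm1$.

The cone over $\Pi_j$ defines an affine toric threefold $Y_j$, and the height defines a function $t$ on it. The divisor $t=0$ is a reduced cycle of planes, with one plane for each vertex and one axis for each edge. Let $w_i$ be the character given by lattice distance from edge $i$. It is a coordinate on axis $i$, and
$$w_{i-1}w_i^{d_i}w_{i+1}=t^{\ell_{C_i}}.\tag{5}$$

Let $\tau$ be the reflection $a\mapsto-a$, composed with the torus element that negates $\chi^b$ and fixes $t$ and $\chi^{a+1/2}$. This involution acts freely away from the origin, and by $-1$ on the two end axes. Hence $\{t=0\}/\tau$ is a chain of planes with both end axes folded. This is the étale local structure of $X$ at $o_j$.

From now on, regard $X$ as a stack with these charts, so with stabilizer $\mathbb Z/2$ at each $o_j$. Its dualizing sheaf is invertible and pulls back to $K_Z+D$. In particular its coarse space is projective. Let $X^\circ$ be the complement of the two pinch points.

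### 3.2 The log structure

Along the normal crossing part of $C/\iota_C$, a log structure of type $xy=t^{\ell_C}$ over the standard log point is the same as a symmetric trivialization $h_C=x\otimes y$ of $N_C^*\otimes\iota_C^*N_C^*$. Indeed, two charts $(x,y)$ and $(gx,g'y)$ define isomorphic structures exactly when $gg'=1$ on the double curve, and the isomorphism is then unique.

Choose a rational section $h_C$ with order $d_i$ at each node, order 4 at $P_1$ and $P_2$, and no other zeros or poles. It exists because these orders add up to $-2C^2$:
$$\begin{aligned}
&E:\ 0+2+2\cdot0=2,\\
&Q:\ 2(-1)-2-2+2\cdot0=-6, &&R:\ 2(-1)+2(-1)-2+0=-6,\\
&F_1:\ -2+2(-1)+4=0, &&F_2:\ 2(-2)+0+4=0.
\end{aligned}$$
It is symmetric because its divisor is invariant and has even order at the fixed points.

**Lemma 2.** *After the $h_C$ are rescaled by constants, this log structure extends to $X^\circ$, with local model $Y_j$ at $o_j$.*

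*Proof.* Near $o_j$ write
$$h_{C_i}=\gamma_i(w_i)\,w_i^{d_i}\,w_{i-1}\otimes w_{i+1},$$
with $\gamma_i$ a unit. By (5), we need coordinates in which all $\gamma_i=1$.

On a plane adjacent to axis $i$, multiply the normal coordinate by a function of $w_i$ with value 1 at the origin. This makes $\gamma_i$ constant and does not affect the other axes. At an end axis we use the square root of the even function $\gamma_i/\gamma_i(0)$.

Now rescale $w_1,\dots,w_r$ successively to get $\gamma_0=\dots=\gamma_{r-1}=1$. Because $a_{i-1}+d_ia_i+a_{i+1}=0$, such rescalings preserve
$$\gamma_0\gamma_r^{-1}\prod_{0<i<r}\gamma_i^{2a_i}.$$
So the only condition is that this number equal 1. Replacing $h_C$ by $\lambda_Ch_C$ multiplies it by $\prod_C\lambda_C^{M_{jC}}$. By (4), we can satisfy all four conditions. ∎

### 3.3 The pinch points

Make the base change $t=s^2$. Consider the threefold
$$v^2=y^2\zeta+sy.\tag{6}$$
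Its fibre $s=0$ is a pinch point, normalized by $\zeta=w^2$, $v=yw$. Where $\zeta\ne0$, put $y'=y+s/(2\zeta)$. Then (6) becomes $4\zeta(\zeta y'^2-v^2)=t$, so it induces the trivialization $16w^4\,y\otimes\iota^*y$.

Let $y_0$ be a local equation of $F_i$ pulled back from $\mathbb P^1$. Since $h_{F_i}$ has order 4 at $P_i$, it takes this form for $y=y_0\cdot(\text{an even unit in }w)$. **We may replace $y$ by $-y$.** This sign will be chosen in Proposition 3.

Blow up the ideal $(v,y,s)$ in (6). This is the crepant resolution of a curve of $A_1$ singularities. In the chart with $\rho=v/y$ we have
$$s=xy,\qquad x=\rho^2-\zeta .\tag{7}$$
The result is semistable. Its new component $y=0$ is a $\mathbb P^1$-bundle over the $\zeta$-line. It meets $Z=\{x=0\}$ along the bisection $F_i$.

Away from the pinch point, this blow-up subdivides the edge labelled $F_i$ at its midpoint, which is a lattice point after the base change. Extend the subdivision to each $\Pi_j$ by taking the lower convex hull of the function equal to $0$ at the vertices and $-1$ at the midpoints of the $F$-edges. This subdivision is $\tau$-invariant and defines a log blow-up.

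Gluing gives a proper stack $X'$ with a morphism $\pi:X'\to X$. It is reduced, integral and log smooth over the log point with parameter $s$, where "integral" refers to the log morphism. It has finitely many points with stabilizer $\mathbb Z/2$. Its normalized components are a toric blow-up $Z'$ of $Z$ at nodes of $D$, and two ruled surfaces $V_1,V_2$.

Write $\Omega$, $T$ and $\omega=\Lambda^2\Omega$ for the log cotangent, tangent and canonical sheaves. The local models give the following facts.

* The sheaf $\omega=\pi^*\omega_X$ is dualizing, and $R\pi_*\mathcal O_{X'}=\mathcal O_X$.
* Over $X^\circ$, the sheaves $\Omega$ and $T$ are pulled back from $X^\circ$.
* A multiple of the convex function defines a $\pi$-ample line bundle. It extends to every log lifting, and on a smoothing it is $\mathcal O(-b(V_1+V_2))$ for some $b>0$.

## 4. The smoothing

**Proposition 3.** *For a suitable choice of the sign at $P_2$:*

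(a) $h^2(X',T)\le1$;

(b) *$X'$ has no log smooth lifting to $k[s]/(s^2)$;*

(c) *$X'$ has no log smooth lifting to $W/9$ with $s\mapsto0$.*

*Proof of (a).* By duality we must bound $H^0(X',\Omega\otimes\omega)$. A section descends to $X^\circ$, and is determined by its pullback
$$\eta\in H^0(Z,\Omega_Z(\log D)\otimes\omega_Z(D)).$$
Its value at $o_j$ is $\tau$-invariant, so it equals $c_j\,d\log\chi^a\otimes(d\log\chi^a\wedge d\log\chi^b)$ for some $c_j\in k$.

Taking the residue along $C$ in both factors gives a 1-form on $C$ with simple poles at the nodes. Its residue at a node is the corresponding $c_ja_i$. The residue theorem gives $\sum_jc_jM_{jC}=0$ for every $C$. By (4), all $c_j$ vanish, and hence so do these 1-forms. Thus $\eta\in H^0(\Omega_Z\otimes\omega_Z(D))$.

On a fibre $f$, the bundle $\Omega_f\otimes\omega_Z(D)$ has degree $-1$. So $\eta=dz\otimes(\text{a 2-form})$. The residues of $\eta$ along $E,Q,R$ are quadratic differentials $\varphi_C$ with at most simple poles at the nodes. They determine $\eta$, and they sum to zero by the residue theorem on the fibres.

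The Poincaré residues on the two branches along a double curve are opposite, so $\iota_C^*\varphi_C=-\varphi_C$. Lemma 1(b) now gives (a).

*Proof of (b).* Take a nonzero triple from Lemma 1(b). Let $\eta\in H^0(\Omega_Z\otimes\omega_Z(D))$ be the corresponding section. Locally it is $\sum\varphi_C\wedge d\log g_C$, where $g_C$ is an equation of $C$ linear along the fibres.

The open part $\pi^{-1}(X^\circ)$ has a tautological lifting to $k[s]/(s^2)$: pull back $X^\circ$ by $t\mapsto s^2$, and subdivide. Suppose $X'$ lifts. The difference of the two liftings lies in $H^1(X^\circ,T)$. It pulls back to a class
$$\delta\in H^1(Z^\circ,T_Z(-\log D)),\qquad Z^\circ=Z\setminus\{P_1,P_2\}.$$
For $C=E,Q,R$, the image $\delta_C\in H^1(T_C(-\text{nodes}))$ is $\iota_C$-invariant. Hence $\langle\varphi_C,\delta_C\rangle=0$.

Near $P_i$ we may compute $\delta$ using the lifting (6), since $Z$ is locally affine and two local liftings of $X'$ differ by a class in $H^1(T)$. Modulo $s^2$, equation (6) is trivialized by $\zeta\mapsto\zeta+s/y$ where $y\neq0$, and by $y\mapsto y+s/(2\zeta)$ where $\zeta\neq0$. So, up to a universal sign, $\delta$ is locally represented by
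$$\frac1y\partial_\zeta-\frac1{2\zeta}\partial_y\quad\text{on }X,\qquad\text{that is,}\qquad\frac{w\partial_w-y\partial_y}{2w^2y}\quad\text{on }Z.\tag{8}$$

Contraction with $\eta$ maps $T_Z(-\log D)$ into the subsheaf $\mathcal K\subset\omega_Z(E+Q+R)$ of forms with regular residues. This sheaf sits in an exact sequence
$$0\to\omega_Z\to\mathcal K\to\omega_E\oplus\omega_Q\oplus\omega_R\to0.$$
Since all $\langle\varphi_C,\delta_C\rangle$ vanish, $\eta(\delta)$ comes from $H^1(Z^\circ,\omega_Z)$. Its local residues at $P_1$ and $P_2$ therefore sum to zero.

Near $F_2$, extend $w$ so that $Q$ and $R$ are $w=\pm1$ and $E$ is $w=\infty$. Then
$$\eta=\frac{dy_0}{y_0}\otimes dy_0\wedge\Big(\frac{c_+}{w-1}+\frac{c_-}{w+1}+O(y_0)\Big)dw .$$
Here $-(c_++c_-)$ is the polar coefficient of $\varphi_E$ at $\infty$. It is nonzero, because a nonzero quadratic differential on $\mathbb P^1$ with only simple poles has at least four of them.

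Evaluating $dy_0/y_0$ on (8) gives $(\text{an even unit in }w)/(w^2y_0)$. So the local residue at $P_2$ is a nonzero multiple of $c_++c_-$. Replacing $y$ by $-y$ at $P_2$ changes its sign and leaves the residue at $P_1$ unchanged. For at least one sign the sum is nonzero, and then no lifting exists.

*Proof of (c).* In a lifting with $s\mapsto0$, the monomial prime ideals of the log structure define flat liftings of all strata. So $Z'$ lifts together with its boundary curves and their intersection points. For $C=E,Q,R$, the étale double cover $C\to[C/\iota_C]$ lifts, and hence so does $\iota_C$.

The ruling $z$ lifts because $H^1(Z',z^*T_{\mathbb P^1})=0$. Each connected component of the vertical part of the lifted boundary has only constant functions, so it maps to a point of $\mathbb P^1(W/9)$. Thus the seven points and three involutions lift to $W/9$. This contradicts Lemma 1(a). ∎

**Proposition 4.** *$X'$ lifts to a log smooth $\mathcal X/W$ with projective coarse space, with $s$ mapping to a uniformizer. The generic fibre $S$ is smooth and geometrically connected. It has $K_S$ ample, $K_S^2=5$, $\chi(\mathcal O_S)=1$ and $H^*(T_S)=0$.*

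*Proof.* By (A) and Proposition 3(a), the hull over $W[[s]]$ is $W[[s,u_1,\dots,u_d]]/(\Phi)$, with
$$\Phi\equiv 3\alpha+\beta s\pmod{(3,s,u)^2}.$$
Part (b) says that $\beta$ is a unit, and part (c) says that $\alpha$ is a unit. Setting $u=0$ gives a formal lifting over $W$ in which $s$ maps to a uniformizer $s_0$.

For suitable $a\gg0$, an even power of $\omega^a(-b(V_1+V_2))$ descends to an ample line bundle on the coarse space. So the coarse space algebraizes. We recover $\mathcal X$ as its index-one covering stack, with the log structure given by the special fibre.

The generic fibre is smooth, because the local models have smooth generic fibres on which $\tau$ acts freely. It is geometrically connected because $X'$ is reduced and connected. The ample bundle restricts to a positive power of $K_S$. The numerical invariants follow from (1) and (3).

Let $o\in H^2(\mathcal X,T)$ be the obstruction to lifting $\mathcal X$ to $W[\varepsilon]/(\varepsilon^2)$ with $s\mapsto s_0+\varepsilon$. By (a), (b) and Nakayama's lemma, $o$ generates $H^2(\mathcal X,T)$. The class $s_0o$ is the obstruction for $s\mapsto s_0(1+\varepsilon)$. That log structure is pulled back from $W$, so $s_0o=0$. Hence $H^2(T_S)=0$.

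Finally, $H^0(T_S)=0$ and $\chi(T_S)=2K_S^2-10=0$, so $H^1(T_S)=0$. ∎

Fix an isomorphism $\overline{W[1/3]}\cong\mathbb C$. It remains to show that $S(\mathbb C)$ is simply connected. Then $q=0$, and $\chi(\mathcal O_S)=1$ gives $p_g=0$.

## 5. An estimate along the diagonal

### 5.1 Logarithmic forms on $Z$

The bundle $\Omega_Z(\log D)$ is generated by $d\log z$ and the logarithmic derivatives of functions with divisors $Q-R$ and $Q-E-2F_1$. At a node of $E+Q+R$ this follows by taking residues. Elsewhere it follows by restricting to the fibre.

So the tautological class $\xi$ on $\mathbb P_Z=\operatorname{Proj}\operatorname{Sym}\Omega_Z(\log D)$ is nef. By (1),
$$\xi^3=0,\qquad \xi^2\cdot\Gamma=(K_Z+D)\cdot\Gamma\quad\text{for every divisor }\Gamma\text{ on }Z.\tag{9}$$
A nonzero log 1-form cannot vanish along a curve $\Gamma$, since $\xi^2(\xi-\Gamma)<0$. It therefore defines an integral divisor in $\mathbb P_Z$.

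Let $\theta_1,\theta_2$ be the logarithmic derivatives of functions with divisors
$$E+R-2Q+2F_2\qquad\text{and}\qquad Q+R-2E-4F_1 .$$
Their residues along the $F_i$ show that they are linearly independent. So their divisors $\Theta_1,\Theta_2\subset\mathbb P_Z$ are distinct.

The form $\theta_i$ has no residue along $F_i$ and restricts there to $d\log(w^2-1)$. In particular it vanishes at $P_i$. Thus $\Theta_i$ contains the fibre $\Gamma_i$ of $\mathbb P_Z$ over $P_i$, and $\xi\cdot\Gamma_i=1$.

### 5.2 Logarithmic forms on $V_i$

On $V=V_i$ consider $\beta=d\log(\zeta-1)$. It agrees with $\theta_i$ along $F_i$. Near the fibres over $\zeta=1,\infty$, it is a unit times the logarithmic derivative of a primitive character, so it has no zeros there. By (7),
$$d\zeta=2\rho\,d\rho-x\,\frac{dx}{x}.$$
So the only zero of $\beta$ is a simple zero at $P_i$.

The divisor $\Theta\subset\operatorname{Proj}\operatorname{Sym}(\Omega|_V)$ of $\beta$ is therefore the blow-up of $V$ at $P_i$. Let $G$ be its exceptional curve, and let $\tilde f$ be the strict transform of the fibre through $P_i$.

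The bundle $\omega|_V$ is numerically half a fibre. Indeed, it is pulled back from $[F_i/\iota]$, and $(K_Z+D)\cdot F_i=1$. Consequently the tautological class satisfies
$$\xi|_\Theta=\omega-G\equiv\tfrac12(\tilde f-G).$$
If $H_0$ is ample on $\Theta$, then $H=H_0+(H_0\cdot\tilde f)\tilde f$ is nef, with $H\cdot\tilde f=0$ and $H\cdot G>0$. Thus
$$H\cdot\xi|_\Theta<0.\tag{10}$$

### 5.3 The estimate

Remove from $\mathcal X$ the finitely many zero-dimensional log strata and stacky points, and call the result $\mathcal U$. It contains $S$, $P_1$ and $P_2$. Étale locally it is smooth over $W$ or over $W[x,y]/(xy-s_0^\ell)$.

The formal neighbourhood of the log diagonal of $\mathcal U/W$ has structure sheaf locally $\mathcal O_{\mathcal U}[[u_1,u_2]]$. Its augmentation ideal $I$ satisfies $I^i/I^{i+1}=\operatorname{Sym}^i\Omega$.

Fix $\kappa\ge1$, and let $\mathcal E_n$ be $\omega^\kappa\boxtimes\omega^\kappa$ modulo $I^{n+1}$. Via the first projection it is a vector bundle on $\mathcal U$, with graded pieces $\operatorname{Sym}^i\Omega\otimes\omega^{2\kappa}$ for $i\le n$. Put $N=10\kappa+1$.

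**Proposition 5.** *There is a constant $c=c(\kappa)$ with the following property. Let $\sigma\in H^0(\mathcal U,\mathcal E_n)$. Suppose that $\sigma\bmod p$ is nonzero and lies in $I^n$, and that $\sigma\bmod p^N$ lies in $I^\nu$. Then $\nu\le\frac56n+c$.*

*Proof.* The reduction of $\sigma$ is a section of $\operatorname{Sym}^n\Omega\otimes\omega^{2\kappa}$. Let $\sigma_n$ be its restriction to $Z$, extended across the nodes.

We claim $\sigma_n\ne0$. On a general fibre of $V_i$ the bundle $\Omega$ is an extension of $\mathcal O$ by $\mathcal O$, so it is trivial. Such a fibre meets $Z$. A section vanishing on $Z$ thus vanishes on $V_1$ and $V_2$ too, which proves the claim.

*Step 1: vanishing along $\Theta$.* Fix $V=V_i$. Blow up $I$ in the formal neighbourhood of the log diagonal. The exceptional divisor is $\operatorname{Proj}\operatorname{Sym}\Omega$, with conormal bundle $\xi$. Let $u$ be a local equation for it. We regard $\sigma$ as a section on the blow-up, defined modulo $u^{n+1}$.

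Work étale locally near a point of $\Theta$. Let $J_a\subset\mathcal O_{\mathcal U}$ be the ideal of functions vanishing to order at least $a$ along the relevant branch of $V$. The quotient $J_a/J_{a+1}$ is invertible on $V$. It is generated by $p^a$ at smooth points, and by $p^ax^{-\lfloor a/\ell\rfloor}$ on the branch $y=p=0$ of $xy=s_0^\ell$.

Let $\vartheta$ be a local function lifting an equation of $\Theta$. Give $J_a\vartheta^bu^j$ the weight $2a+b+2j$. The blow-up is flat over $\mathcal U$, and $u,\vartheta$ is a regular sequence over $V$. So the associated graded sheaf is
$$\bigoplus_{a,b,j}(J_a/J_{a+1})\otimes\mathcal O_\Theta\cdot\vartheta^bu^j .$$
Another choice of $\vartheta$ differs by a unit and by terms of weight at least 2. The summands therefore glue to the line bundles $(J_a/J_{a+1})\otimes\xi^{j-b}$ on the part of $\Theta$ over $\mathcal U$.

Suppose $\sigma$ is nonzero modulo $(J_N,u^{n+1})$. Its initial form has a nonzero component with $a<N$ and $\nu\le j\le n$. After division by $p^a$, this component is a section of
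$$\xi^{j-b}\otimes\omega^{2\kappa}(N\,\partial V)$$
on $\Theta$ minus finitely many points. Here $\partial V$ is the union of the double curves on $V$.

Intersecting with $H$ and using (10) gives $j-b\le c_1$, where $c_1$ depends only on $\kappa$. So the initial weight is at least $3\nu-c_1$. In all cases, then,
$$\sigma\text{ has weight at least }3\nu-c_1\text{ modulo }(J_N,u^{n+1}).\tag{11}$$

*Step 2: transfer to $Z$.* Work at a point over $P_i$, in the coordinates (7). There $J_a=(y^a)$ and $Z=\{x=0\}$. Since $\beta$ and $\theta_i$ agree on $F_i$, we can choose $\vartheta$ to lift an equation of $\Theta_i$ as well.

Put $b_0=3\nu-2n-2N-c_1$. We may assume $b_0>0$, as otherwise the desired inequality holds. Setting $x=0$ in (11) gives
$$u^n\sigma_n\in(y^N,\vartheta^{b_0},u^{n+1}).$$
Over $Z$ the sequence $y,\vartheta,u$ is regular. Hence $\sigma_n\in(y^N,\theta_i^{b_0})$ on $\mathbb P_Z$ near $\Gamma_i$.

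Write $\sigma_n=\theta_i^b\sigma'$ with $\sigma'|_{\Theta_i}\ne0$. If $b<b_0$, then $\sigma'\in(y^N,\theta_i)$. The divisor of $\sigma'|_{\Theta_i}$ then contains $N\Gamma_i$. Since $\xi$ is nef, (9) gives
$$N\le\xi^2\cdot\big((n-b)\xi+2\kappa(K_Z+D)\big)=10\kappa,$$
a contradiction.

So both $\theta_1^{b_0}$ and $\theta_2^{b_0}$ divide $\sigma_n$. Since $\Theta_1\neq\Theta_2$, we get $2b_0\le n$, that is, $6\nu\le5n+4N+2c_1$. ∎

Let $\widehat H_\kappa=\varprojlim H^0(S,\mathcal E_n)$. This is the space of formal sections of $K_S^\kappa\boxtimes K_S^\kappa$ along the diagonal of $S\times S$.

**Corollary 6.**

(a) *$\widehat H_\kappa$ is finite dimensional.*

(b) *For $\sigma\in\widehat H_\kappa$, let $a(n)\ge0$ be the least integer such that $p^{a(n)}\sigma\bmod I^{n+1}$ extends to $\mathcal U$. Then $a(n)=O(\log n)$.*

*Proof.* A nonzero section of $\operatorname{Sym}^n\Omega_S\otimes K_S^{2\kappa}$ can be scaled to be integral and nonzero modulo $p$. Proposition 5 with $\nu=n$ then gives $n\le6c$. This proves (a).

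The sequence $a(n)$ is nondecreasing. Suppose $a(n)>a(n-1)$ with $n$ large, and put $n'=\lfloor\frac56n+c\rfloor$. If $a(n')\le a(n)-N$, then $p^{a(n)}\sigma$ contradicts Proposition 5 with $\nu=n'+1$. So $a(n)<a(n')+N$ at every large jump, which gives (b). ∎

## 6. The fundamental group

### 6.1 It is finite

Let $Y\to S(\mathbb C)\times S(\mathbb C)$ be the connected covering corresponding to the diagonal subgroup of $\pi_1\times\pi_1$. Its degree is $|\pi_1(S(\mathbb C))|$.

A neighbourhood of the diagonal lifts to $Y$. By the identity theorem and GAGA, $H^0(Y,K_Y^\kappa)$ injects into $\widehat H_\kappa\otimes\mathbb C$. By (D) and Corollary 6(a), the degree is finite.

So $G=\pi_1(S(\mathbb C))$ is finite. The universal cover is an algebraic $G$-torsor $\tilde S\to S$, defined over a finite extension $K'$ of $W[1/3]$. We now work over $K'$ and its ring of integers.

### 6.2 The universal cover is unramified in codimension one

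Let $L\subset\tilde L$ be the function fields of $S$ and $\tilde S$. A component of the special fibre defines an absolute value on $L$. Extend it to $\tilde L$. By (C), after enlarging $K'$, we may assume that the ramification index is one. We show that the residue field extension is separable.

Choose étale coordinates $x_1,x_2$ at the generic point of the component. Let
$$\mathrm T:\tilde L\to\tilde L[[u_1,u_2]],\qquad x_j\mapsto x_j+u_j,$$
be the Taylor expansion. For $g\in L$, the coefficients of $\mathrm Tg$ are bounded.

For large $\kappa$, there are sections of $K_{\tilde S}^\kappa$ whose quotients $g_1,\dots,g_d$ by a local generator of $\omega^\kappa$ form an $L$-basis of $\tilde L$. The formal diagonal of $\tilde S$ is finite étale over that of $S$. Hence each series $\operatorname{Tr}_{\tilde L/L}(g_i\cdot\mathrm Tg_j)$ is the expansion of an element of $\widehat H_\kappa\otimes K'$.

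By Corollary 6(b), these series converge on the open unit bidisc. The trace form is nondegenerate, so the $\mathrm Tg_j$ converge there too. The same then holds for $\mathrm Tg$ for all $g\in\tilde L$.

For $0<r<1$, the Gauss norm $\|\mathrm Tg\|_r$ is multiplicative in $g$ and is at least $|g|$. Applying this to $g^{-1}$ gives $\|\mathrm Tg\|_r=|g|$. Letting $r\to1$, we get $|\partial g/\partial x_j|\le|g|$.

So the derivations $\partial/\partial x_j$ descend to the residue field of $\tilde L$. Thus $dx_1,dx_2$ form a basis of its differentials over $k$, and the residue extension is separable.

By (B), $\tilde S$ extends to a Kummer étale $G$-torsor on the model. Its special fibre is connected and Cohen–Macaulay, so it is connected in codimension one. By (B) again, it induces a Kummer étale $G$-torsor $\mathcal T$ on $X^\circ$, over the extended log point. This torsor is generically étale, and its components are connected to one another through the double curves.

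### 6.3 The torsor is trivial

Over $U=Z\setminus D$ the torsor $\mathcal T$ is étale, and it is tame along $D$. Let $A\subset G$ be the stabilizer of a connected component of $\mathcal T|_U$. Fixing compatible roots of unity, let $\mu_C\in A$ be a generator of inertia along $C$.

*The group $A$ is abelian.* The curves $Q$ and $R$ are ample, so their preimages in the normal $A$-cover of $Z$ are connected. These preimages are unibranch by Abhyankar's lemma, hence irreducible. So the two inertia groups are normal. They are central, because conjugation preserves the tame character.

The quotient cover by $\langle\mu_Q,\mu_R\rangle$ restricts on a general fibre to a tame cover of $\mathbb A^1$, which is trivial. It therefore comes from a cyclic cover of the base branched at $0$ and $\infty$. Hence $A$ is abelian, and
$$A=\langle\mu_Q,\mu_R,\mu_{F_1}\rangle=\langle\mu_Q,\mu_R,\mu_{F_2}\rangle.\tag{12}$$

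*The group $A$ is normal in $G$.* Along $C$ minus its nodes and pinch points, $\mathcal T$ specializes to an étale torsor $\mathcal T_C$ on the punctured normal bundle. Its monodromy group contains $\mu_C$, and also $\mu_{C'}$ for every $C'$ meeting $C$. By (12) this group is $A$. So the components of $\mathcal T_C$ correspond bijectively to those of $\mathcal T|_U$.

Since $\mathcal T$ is defined on $X^\circ$, the torsor $\mathcal T_C$ is invariant under the gluing map of punctured normal bundles. This map covers $\iota_C$ and sends a normal vector $n$ to the vector $n'$ with $h_C(n,n')=1$. It induces a $G$-equivariant permutation of $G/A$, that is, an element $g_C\in N_G(A)/A$. By connectedness, $A$ and lifts of the $g_C$ generate $G$. So $A$ is normal.

*We have $G=A$.* Each log inertia group is generated by the inertia at a vertex, which is trivial, and by edge directions, which give conjugates of the $\mu_C^{\pm1}$. So the induced $G/A$-torsor is étale, both on $X^\circ$ and on $X'$.

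It is trivial on the fibre $\mathbb P^1$ of $\pi$ over the first pinch point. By proper base change it is trivial over an étale neighbourhood of that point. The fold along $F_1$ therefore glues each sheet to itself, so $g_{F_1}=1$.

At $o_j$ the torsor is given by a homomorphism $\mathbb Z/2\to G/A$. The image of the generator is conjugate to both $g_{C_0}$ and $g_{C_r}$, where $C_0,C_r$ are the ends of chain $j$. The four pairs of ends are
$$(F_1,Q),\quad(Q,E),\quad(E,R),\quad(R,F_2).$$
Hence all $g_C=1$, and $G=A$.

*The group $A$ is trivial.* Since $G$ is abelian, the gluing maps preserve the monodromy homomorphisms. Applied to the coordinate loops in (5), this gives, for every middle edge,
$$2\mu_{C_i}=0,\qquad\mu_{C_{i-1}}+d_i\mu_{C_i}=\mu_{C_{i+1}}.$$
Every component occurs as a middle edge, so $2A=0$. The table in §3.1 now yields:

| triple | $d_i$ | consequence |
|---|---|---|
| $Q,F_2,R$ | $-2$ | $\mu_Q=\mu_R$ |
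| $F_2,R,Q$ | $-1$ | $\mu_{F_2}=0$ |
| $R,E,F_2$ | $0$ | $\mu_R=0$ |

By (12), $A=0$. Hence $\pi_1(S(\mathbb C))=1$. Together with Proposition 4, this proves the Theorem. ∎
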